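\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ini}{\mathrm{in}}

\begin{document}

\title{Tightness and equilibration of non-symmetric solutions to aggregation-diffusion equations with weak interaction forces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the second moment of solutions to aggregation-diffusion equations uniformly in time, in every dimension $d\ge2$. The attraction force may decay like $r^{-\alpha}$ with any $\alpha<3$, and the diffusion exponent is required to exceed an explicit number smaller than $2$. No symmetry or energy condition is placed on the initial data. As a consequence, solutions converge to the unique steady state when $m\ge2$ and the potential is smooth away from the origin, and also for the 3D Keller--Segel equation with $m>3/2$. For radial solutions in 2D we prove that the support stays bounded in the whole range $m>(\alpha+1)/2$, which is optimal.
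\end{abstract}

\section{Introduction}

This paper concerns the behavior as $t\to\infty$ of solutions to
\begin{equation}\label{eq}
\partial_t\rho+\nabla\cdot(\rho u)=\Delta\rho^m,\qquad u=u[\rho]:=-\nabla W*\rho,\qquad x\in\R^d,\quad m>1.
\end{equation}
Here $\rho$ is a probability density and $W=W(|x|)$ is attractive, that is, $W'>0$. The equation describes swarming with local repulsion, and for Newtonian $W$ it is the Keller--Segel model with degenerate diffusion. With $p(s)=\frac m{m-1}s^{m-1}$ and $v=u-\nabla p(\rho)$, it reads $\partial_t\rho+\nabla\cdot(\rho v)=0$, and it dissipates an energy:
\begin{equation}\label{energy}
E=\frac1{m-1}\int\rho^m+\frac12\int\rho\,W*\rho,\qquad E'(t)=-D(t),\qquad D:=\int\rho|v|^2.
\end{equation}
A \emph{steady state} is a bounded probability density with $\nabla\rho^m=\rho\,u[\rho]$.

Steady states are well understood. They exist when attraction dominates at large scales \cite{Bed}, they are radially decreasing up to translation \cite{CHVY}, and they are unique for $m\ge2$ \cite{DYY}. Their quantitative stability is studied in \cite{Deng1}, and sharp convergence rates in 1D in \cite{Deng2}. The obstacle to global convergence is \emph{tightness}: one must show that no mass is lost at infinity. The energy does not give this when $W$ is \emph{weakly confining}, meaning $W(\infty)<\infty$.

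Kim and Yao \cite{KY} proved convergence of radial solutions for the Newtonian potential and certain regularizations of it. Carrillo, Hittmeir, Volzone and Yao \cite{CHVY} treated general data for the 2D Newtonian potential, which is unbounded at infinity. For general weakly confining potentials, Shu proved equilibration in 1D for even data below an energy threshold \cite{S1D}. The work closest to ours is Shu's 2D paper \cite{S2D}. It assumes
\begin{equation}\label{shu}
0<W'(r)\le \frac Cr,\qquad -\alpha\le\frac{rW''(r)}{W'(r)}\le A,\qquad 1<\alpha<3,\qquad m>\frac{\alpha+1}2,
\end{equation}
and bounds $\int\rho\ln(1+|x|)$ uniformly in time for radial, compactly supported data with $E(0)<\frac12W(\infty)$. We know of no earlier tightness theorem for general data with a weakly confining potential.

Theorem \ref{main} below gives such a result. It covers all the potentials in \eqref{shu}, all dimensions $d\ge2$, all $m\ge2$ and a range of $m<2$. Its conclusion is a bound on the second moment. Two difficulties appear without symmetry.
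\begin{itemize}
\item The solution may break into many clusters. In the time derivative of the second moment, the pressure and self-attraction of each cluster are much larger than the attraction between clusters. We cancel them by cutting the level sets of $\rho$ into parallel segments and moving the short ones rigidly. This is an infinitesimal form of continuous Steiner symmetrization \cite{Br}, which was applied to \eqref{eq} in \cite{CHVY,S1D,S2D}. The resulting virial inequality shows that almost all the mass gathers in one cluster.
\item A tail of vanishing mass could still travel far and drag that cluster along. We show that the energy the tail can dissipate is essentially proportional to its mass. This is enough to bound its second moment.
\end{itemize}

For radial solutions in 2D, Theorem \ref{radial} improves the result of \cite{S2D} in its whole range: the support stays bounded, and no energy condition is needed.

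The natural conjecture in 2D is that \eqref{shu} alone implies tightness for all data. We do not reach it completely. For non-radial data we need $m>m_*$, where $m_*<2$ exceeds $(\alpha+1)/2$ by less than $0.2$. We also do not treat $\alpha\ge3$, and we obtain no convergence rate.

Section 2 states the results and derives the main theorem from the intermediate ones. Section 3 collects basic lemmas. Section 4 proves the virial inequality, Section 5 constructs the main cluster, and Section 6 estimates the tail. Section 7 treats radial solutions and the optimality of the exponent.

\section{The main result}

The letters $c,C$ denote positive constants that are independent of time. A \emph{solution} is a nonnegative distributional solution $\rho\in C([0,\infty);L^1)$ of \eqref{eq} with $\rho(0)=\rho_\ini$, such that $\rho\in L^\infty((0,T)\times\R^d)$ and $\rho^m\in L^2(0,T;H^1)$ for every $T$. Our results apply to every solution; see \cite{BRB} for the well-posedness theory. We write $M_2(t)=\int|x|^2\rho$, and $\rho(S)$ for the mass of a set $S$.

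\subsection{Assumptions}

Let $d\ge2$ and $1<\alpha<3$, and put $k=\alpha-1$.
\begin{itemize}
\item {\bf (A1)} $W\in C^2(0,\infty)$ and $W'>0$. For $r\ge1$, $W'(r)\ge cr^{-\alpha}$ and $|rW''(r)|\le CW'(r)$.
\item {\bf (A2)} $W'(r)\le C(r^{1-d}+r^{-1})$ for all $r>0$.
\item {\bf (A3)} $m>2-\dfrac2d$ and $m>m_*:=1+\dfrac{2k}{2k+(d-k)(2-k)}$.
\item {\bf (A4)} $\rho_\ini$ is a bounded probability density with finite second moment. We place the origin at its center of mass.
\end{itemize}
Some comments are in order.
\begin{itemize}
\item For $d=2$, \eqref{shu} implies {\bf (A1)} and {\bf (A2)}.
\item Since $m_*<2$, every $m\ge2$ is allowed. For the Newtonian potential in 3D we have $\alpha=2$, and {\bf (A3)} reads $m>3/2$.
\item The condition $m>m_*$ is equivalent to $\frac{k(2-m)_+}{m-1}<(d-k)(1-\frac k2)$. It implies $d(m-1)>k$. It also lets us fix $\theta,\kappa\in(0,1)$ such that
\begin{equation}\label{exps}
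2\theta+k+3\kappa\le2,\qquad \frac{(k+2\kappa)(2-m)_+}{m-1}+2\kappa\le(d-k)\theta.
\end{equation}
\end{itemize}

\subsection{The main result}

\begin{theorem}\label{main}
Assume {\bf (A1)}--{\bf (A4)}. Then every solution of \eqref{eq} satisfies
\[
\sup_{t\ge0}\int|x|^2\rho(t,x)\,dx<\infty.
\]
Every sequence $t_n\to\infty$ has a subsequence along which $\rho(t_n)$ converges in $L^1\cap L^\infty$ to a compactly supported steady state that is radially decreasing about the origin. If $m\ge2$ and $W\in C^\infty(0,\infty)$, or if $d=3$ and $W$ is Newtonian, then this steady state $\rho_\infty$ is unique and $\rho(t)\to\rho_\infty$ in $L^1\cap L^\infty$ as $t\to\infty$.
\end{theorem}

\begin{theorem}\label{radial}
Let $d=2$, $1<\alpha<3$ and $m>(\alpha+1)/2$. Let $W\in C^2(0,\infty)$ satisfy $0<W'(r)\le C/r$ and $rW''(r)\ge-\alpha W'(r)$ for all $r>0$. Then every radial solution with bounded, compactly supported initial probability density is supported in a fixed ball for all $t\ge0$.
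\end{theorem}

\begin{proposition}\label{sharp}
Let $d=2$, $1<\alpha<3$ and $1<m\le(\alpha+1)/2$. Let $W'(r)=\lambda r^{-1}(1+r)^{1-\alpha}$, which satisfies the conditions on $W$ in both theorems. If $\lambda>0$ is small, no solution with data as in {\bf (A4)} is tight, even up to translations.
\end{proposition}

We first deduce Theorem \ref{main} from Theorem \ref{tail} below and Lemmas \ref{bounds}, \ref{compact} and \ref{steady}.

\begin{proof}[Proof of Theorem \ref{main}]
{\bf STEP 1}: the second moment. By Lemma \ref{bounds}, $\int_0^\infty D<\infty$. For $s>0$, the first inequality in \eqref{odes} gives
\[
\frac d{dt}(\cE+s)^\eta\le-c(\cE+s)^{\eta-1}G+CD.
\]
Integrating and letting $s\to0$, we find that $\cE^{\eta-1}G\,1_{\{\cE>0\}}$ is integrable on $[T,\infty)$. Since $\cM\ge1$, the second inequality in \eqref{odes} gives
\[
\frac d{dt}\cM^\eta\le C\cE^{\eta-1}G\,1_{\{\cE>0\}}+CD.
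\]
Hence $\cM$ is bounded, and so is $M_2$.

{\bf STEP 2}: convergence. By Lemma \ref{compact}, a subsequence of $\rho(t_n)$ converges to a steady state. The limit has finite second moment and center of mass $0$. By Lemma \ref{steady} it is compactly supported and radially decreasing about the origin.

For $m\ge2$, \cite[Theorem 1.1]{DYY} states that there is at most one bounded steady state of mass one, up to translation. Its hypotheses are that $W\in C^\infty(0,\infty)$, $W'>0$, $W'\le Cr^{j-1}$ near $0$ for some $j>-d$, $W'$ is bounded on $[1,\infty)$, and $W_+(a+b)\le C(1+W(1+a)+W(1+b))$ for $a,b\ge0$. The last three follow from {\bf (A2)} after normalizing $W(1)=0$. For the 3D Newtonian potential and $m>4/3$, the radial steady state of given mass is unique \cite{LY,KY}. In both cases all subsequential limits coincide.
\end{proof}

\subsection{The virial inequality}

Let $N$ be the uniform bound on the solution given by Lemma \ref{bounds}. A pair $\tau,\sigma\ge0$ is \emph{admissible} if $\rho=\tau+\sigma$ is a probability density with $\rho\le N$, $\tau$ is uniformly continuous, and $\nabla\tau^m\in L^1$. For such a pair put $\delta=\int\tau$ and
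\begin{gather*}
J=\tau u[\rho]-\nabla\tau^m,\qquad \Pi(L)=\iint_{L\le|x-y|<2L}\tau(x)\rho(y),\\
\cV[\tau,\sigma]=d\int\tau^m-\frac12\iint|x-y|W'(|x-y|)\,\tau(x)\big(\tau(y)+2\sigma(y)\big).
\end{gather*}
For a solution and $\sigma=0$ we have $J=\rho v$ and $\cV=\frac12M_2'$.

\begin{theorem}\label{virial}
There are $L_0\ge1$ and $c,C>0$, depending only on $d,m,W,N,\theta,\kappa$, with the following property. Let $(\tau,\sigma)$ be admissible, with
\begin{equation}\label{mom}
\int\big(|x|^2\rho+|x||\nabla\tau^m|\big)<\infty.
\end{equation}
If $L\ge L_0$ and $\Pi(L)\ge\delta L^{-\kappa}$, then
\[
\cV[\tau,\sigma]\le-c\,\delta L^{-k-\kappa}+CL^\theta\|J\|_{L^1}.
\]
\end{theorem}

The trivial bound for the last term would involve the diameter of the whole configuration. The gain is that only $L^\theta$ appears.

\subsection{The main cluster and its tail}

Given $R\ge1$, fix a smooth radial $\psi\ge0$ that equals $|y|^2/2$ on $B_{4R}$ and is constant outside $B_{5R}$.

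\begin{theorem}\label{trap}
Assume {\bf (A1)}--{\bf (A4)}. For every sufficiently large $R$ there are $c_0,C>0$ with the following property. For every small $\varepsilon>0$ there are $T\ge1$ and a $C^1$ curve $X(t)$, $t\ge T$, such that, with $r=|x-X(t)|$,
\begin{gather}
\int\nabla\psi(x-X)\rho=0,\qquad \rho(\{r\ge2R\})<\varepsilon,\label{center}\\
|X'|\le C\varepsilon,\qquad u\cdot\nabla r\le-c_0\quad\text{for }3R\le r\le15R,\label{inward}\\
\nu_0:=\rho(\{4R\le r\le15R\})\le CD\quad\text{for a.e. }t.\label{shell}
\end{gather}
\end{theorem}

\begin{theorem}\label{tail}
Assume {\bf (A1)}--{\bf (A4)} and put $\eta=\kappa/4$. There are $T\ge1$, locally absolutely continuous functions $\cE\ge0$ and $\cM\ge1+\frac12M_2$, and a function $G\ge0$, such that for a.e. $t\ge T$,
\begin{equation}\label{odes}
\cE'\le-cG+C\cE^{1-\eta}D,\qquad \cM'\le C\Big(\frac{\cM}{\cE}\Big)^{1-\eta}G\,1_{\{\cE>0\}}+CD.
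\end{equation}
\end{theorem}

Here $\cE$ and $G$ are the energy and dissipation of the tail. The function $\cM$ is essentially the second moment with the internal variance of the main cluster removed.

\section{Some lemmas}

This section uses only {\bf (A2)}, {\bf (A4)} and $m>2-2/d$. If $0\le f\le N$, $N\ge1$ and $\int f\le1$, splitting the convolutions gives
\begin{equation}\label{conv}
|\nabla W|*f\le CN^{1-1/d}\Big(\int f\Big)^{1/d},\qquad (|x||\nabla W|)*f\le CN.
\end{equation}
So $u$ is bounded on bounded time intervals.

The chain rule of \cite{AL} allows us to test \eqref{eq} with Lipschitz functions of $\rho^m$ that vanish at $0$, multiplied by cutoffs. We use $(p(\rho)-p(s))_+$ and let $s\to0$. This shows that $D$ is locally integrable, and that for bounded $C^1$ functions $\zeta(t,x)$ with bounded derivatives,
\begin{equation}\label{chain}
\frac d{dt}\int\zeta\frac{\rho^m}{m-1}=\int\rho v\cdot\nabla\big(\zeta p(\rho)\big)+\int\partial_t\zeta\,\frac{\rho^m}{m-1}.
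\end{equation}
The continuity equation then gives conservation of mass, local absolute continuity of $M_2$, and \eqref{energy}. For Lipschitz vector fields $Z$,
\begin{equation}\label{weak}
\int\rho v\cdot Z=\int\rho^m\,\nabla\cdot Z-\frac12\iint\big(Z(x)-Z(y)\big)\cdot\nabla W(x-y)\rho(x)\rho(y).
\end{equation}
In particular $\int\rho v=0$, the center of mass stays at $0$, and $\iint|x-y|^2\rho(x)\rho(y)=2M_2$.

\begin{lemma}\label{bounds}
The solution satisfies $\rho\le N$ for some $N\ge1$, and $\int_0^\infty D<\infty$. It is H\"older continuous in $x$, with exponent $\beta>0$ and constant uniform in $t\ge1$, and it is jointly continuous for $t>0$.
\end{lemma}

\begin{proof}
The bound is standard, and we recall the argument. Let $N$ be the supremum of $\rho$ up to a finite time, and suppose $N\ge\max\{1,2\|\rho_\ini\|_\infty\}$. For $N/2\le a\le N$ let $V(a)$ be the supremum of $|\{\rho>a\}|$ over that time interval. Testing with $w=(\rho-a)_+$ and using \eqref{conv} gives
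\[
\frac d{dt}\int w^2+cN^{m-1}\int|\nabla w|^2\le CN^{5-m-2/d}V(a).
\]
The Faber--Krahn inequality gives $\int|\nabla w|^2\ge cV(a)^{-2/d}\int w^2$. Hence, for $b>a$,
\[
(b-a)^2V(b)\le CN^{6-2m-2/d}V(a)^{1+2/d}.
\]
Since $V(N/2)\le2/N$, Stampacchia's iteration yields $N/2\le CN^{3-m-2/d}$. The exponent is less than $1$, so $N\le C$.

Now $\rho$ and $u$ are uniformly bounded. Bounded weak solutions of $\partial_t\rho+\nabla\cdot(\rho u)=\Delta\rho^m$ with bounded drift are H\"older continuous in the interior, with constants depending only on $d,m$ and the two bounds (\cite[Theorem 4.1]{KZ}; see also \cite{HZ}). Finally, $W$ is locally integrable and increasing, so $E$ is bounded below.
\end{proof}

\begin{lemma}\label{compact}
If $t_n\to\infty$ and $\rho(t_n,\cdot+x_n)$ is tight, then a subsequence converges in $L^1\cap L^\infty$ to a steady state.
\end{lemma}

\begin{proof}
Tightness and equicontinuity give a convergent subsequence. Choose $t_n'\in[t_n,t_n+1]$ with $D(t_n')\to0$. For Lipschitz $\phi$,
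\[
\Big|\int\phi\,\big(\rho(t_n')-\rho(t_n)\big)\Big|\le\|\nabla\phi\|_\infty\int_{t_n}^{t_n+1}\sqrt D\to0.
\]
Hence $\rho(t_n',\cdot+x_n)$ has the same limit, again in $L^1\cap L^\infty$. We pass to the limit in $\|\rho u-\nabla\rho^m\|_{L^1}\le\sqrt D$ using \eqref{conv}.
\end{proof}

\section{Proof of Theorem \ref{virial}: rigid and loose segments}

Let $(\tau,\sigma)$ be admissible and let $e$ be a unit vector. Write $x_e=x\cdot e$, and $\langle\cdot\rangle$ for the average over $e$. Split the subgraph $\Omega=\{(x,h):0<h<\rho(x)\}$, equipped with Lebesgue measure, into
\[
\Omega_\tau=\{0<h<\tau(x)\},\qquad \Omega_\sigma=\Omega\setminus\Omega_\tau.
\]
Points of $\Omega$ are denoted $a=(x,h)$ and $a'=(y,h')$.

The \emph{segment} through $a\in\Omega_\tau$ is the component of $\{\tau>h\}\cap(x+\R e)$ that contains $x$, placed at height $h$. It is bounded because $\tau\to0$ at infinity. Declare a measurable family of segments to be \emph{rigid}. All other points of $\Omega$, including those of $\Omega_\sigma$, are \emph{loose}. A \emph{piece} is a rigid segment or a single loose point. Let $\xi(a)$ be the $e$-coordinate of the midpoint of the piece containing $a$.

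For a nondecreasing Lipschitz function $\gamma$, set
\begin{align*}
\cT_e&=\int_{\Omega_\tau}\gamma(\xi(a))\frac{J_e(x)}{\tau(x)}\,da+\int\gamma(x_e)\,\sigma\,u_e[\tau]\,dx,\\
\cA_e&=\frac12\iint_{\Omega^2\setminus\Omega_\sigma^2}\big(\gamma(\xi(a))-\gamma(\xi(a'))\big)\,\partial_eW(x-y)\,da\,da',\\
P_e&=\int_{\{a\in\Omega_\tau\text{ loose}\}}\gamma'(x_e)\,p(\tau(x))\,da.
\end{align*}
We assume either that $\gamma$ is bounded, or that \eqref{mom} holds and the rigid segments have bounded length. Then all three integrals converge absolutely.

\begin{lemma}\label{seg}
We have $\cT_e\le P_e-\cA_e$. Moreover, the average of $\partial_eW(x-y)$ over two pieces on distinct lines has the same sign as the difference of their values of $\xi$. Consequently, discarding any family of pairs of pieces can only decrease $\cA_e$.
\end{lemma}

\begin{proof}
We have $J/\tau=u[\rho]-\nabla p(\tau)$. By symmetrization, the terms of $\cT_e$ containing $u$ add up to $-\cA_e$.

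Consider the pressure term on a segment $I$ at height $h$. At both endpoints $\tau=h$. If $I$ is rigid, $\gamma(\xi)$ is constant on $I$, and its contribution is zero. Otherwise its contribution is
\[
-\int_I\gamma(x_e)\,\partial_ep(\tau)=\int_I\gamma'(x_e)\big(p(\tau)-p(h)\big)\le\int_I\gamma'(x_e)\,p(\tau).
\]
Integration over lines and heights proves the inequality.

The sign property is the one behind Steiner symmetrization in \cite{CHVY}. For two fixed lines, $\partial_eW(x-y)=f(x_e-y_e)$, where $f$ is odd and positive on $(0,\infty)$. The claim is clear for two points. Otherwise let $s>0$ be the difference of the midpoints. Then $x_e-y_e-s$ has an even density $\phi$ that is nonincreasing on $[0,\infty)$, and the average equals
\[
\int_0^\infty f(z)\big(\phi(z-s)-\phi(z+s)\big)\,dz.
\]
The bracket is nonnegative and has integral $\int_{-s}^s\phi>0$. The cases $s\le0$ follow by symmetry.
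\end{proof}

Few directions can carry a long segment. Indeed, a segment through $(x,h)$ of length greater than $\ell$ contains one of the sets $\{x\pm se:0<s<\ell/2\}$. In polar coordinates, the proportion of directions $e$ for which this happens is therefore at most
\begin{equation}\label{few}
C\ell^{-d}\,\big|\{y:\ \ell/4\le|x-y|<\ell/2,\ \tau(y)>h\}\big|.
\end{equation}

\begin{proof}[Proof of Theorem \ref{virial}]
Take $\gamma(s)=s$. Declare a segment rigid if its length is at most $\ell$, where $\ell\in[L^\theta,L/8]$ is chosen in STEP 3. Then $|\xi(a)-x_e|\le\ell/2$. If $\xi(a)$ is replaced by $x_e$ in $\cT_e$, integration by parts and symmetrization turn $\langle\cT_e\rangle$ into $\cV/d$. Thus
\begin{equation}\label{v0}
\cV/d\le\langle P_e\rangle-\langle\cA_e\rangle+\ell\|J\|_{L^1}.
\end{equation}

{\bf STEP 1}: the attraction. Discard the pairs of pieces with $|\xi(a)-\xi(a')|\le\ell$. On the remaining pairs the integrand of $\cA_e$ is pointwise nonnegative. They include all pairs with $|z_e|>2\ell$, where $z=x-y$. On those, the integrand is at least $z_e^2W'(|z|)/(2|z|)$. Averaging over $e$ and using {\bf (A1)}, we get
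\begin{equation}\label{v1}
\langle\cA_e\rangle\ge c\iint_{|x-y|\ge4\ell}|x-y|^{-k}\tau(x)\rho(y)\ge c\ell^{-k}\Pi(4\ell)+cL^{-k}\Pi(L).
\end{equation}

{\bf STEP 2}: the pressure. Define $h_0$ by $h_0^{m-1}=L^{-k-2\kappa}$. Points with $\tau(x)\le h_0$ contribute at most $Ch_0^{m-1}\delta$ to $P_e$. At the other points $p(\tau)\le Ch_0^{-(2-m)_+}\tau$, and we integrate \eqref{few} in $h$. By \eqref{exps}, $h_0^{-(2-m)_+}\ell^{k-d}\le L^{-2\kappa}$. Therefore
\begin{equation}\label{v2}
\langle P_e\rangle\le CL^{-k-2\kappa}\delta+CL^{-2\kappa}\ell^{-k}\Pi(\ell/4).
\end{equation}

{\bf STEP 3}: the choice of $\ell$. Fix an integer $n\ge k/\kappa$ and put $\ell_j=16^jL^\theta$ for $0\le j\le n$. For large $L$ these are at most $L/8$.

If $\Pi(\ell_j/4)\le L^\kappa\Pi(4\ell_j)$ for some $j<n$, take $\ell=\ell_j$. For large $L$, the last term of \eqref{v2} is then absorbed by the term $c\ell^{-k}\Pi(4\ell)$ in \eqref{v1}. Otherwise, since $4\ell_j=\ell_{j+1}/4$, we have $\Pi(\ell_n/4)\le L^{-n\kappa}\delta\le L^{-k}\delta$, and we take $\ell=\ell_n$. In both cases \eqref{v0} gives
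\[
\cV\le-cL^{-k}\Pi(L)+CL^{-k-2\kappa}\delta+CL^\theta\|J\|_{L^1}.
\]
As $\Pi(L)\ge\delta L^{-\kappa}$, the theorem follows for large $L_0$.
\end{proof}

\section{Proof of Theorem \ref{trap}: the main cluster}

Call a probability density $\rho$ \emph{confined} if
\[
\iint_{L\le|x-y|<2L}\rho(x)\rho(y)\le L^{-\kappa}\qquad\text{for all }L\ge L_0.
\]
Then $\iint_{|x-y|\ge L}\rho(x)\rho(y)\le CL^{-\kappa}$ for $L\ge L_0$. So confined densities form a family that is tight up to translations. This family is closed in $L^1$.

\begin{lemma}\label{times}
There is a sequence $t_n\to\infty$ such that $\rho(t_n)$ is confined.
\end{lemma}

\begin{proof}
Suppose not. Then for a.e. large $t$, Theorem \ref{virial} applies to $(\rho(t),0)$ with some $L\ge L_0$, and $L^{2-\kappa}\le2M_2$. Since $\|J\|_{L^1}\le\sqrt D$, Young's inequality and \eqref{exps} give
\[
M_2'\le-cL^{-k-\kappa}+CL^{2\theta+k+\kappa}D\le-cM_2^{-\frac{k+\kappa}{2-\kappa}}+CM_2D.
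\]
As $D$ is integrable, Gronwall's lemma bounds $M_2$. But then $M_2'\le-c+CD$, so $M_2$ becomes negative, a contradiction.
\end{proof}

\begin{lemma}\label{steady}
A steady state $\rho\le N$ with finite second moment is confined. There is $R_0$ such that every confined steady state $\rho\le N$ is radially decreasing about some point, and is supported in the ball of radius $R_0$ about that point.
\end{lemma}

\begin{proof}
For a steady state, $(\rho,0)$ is admissible and $J=0$. If the second moment is finite, then \eqref{mom} holds and $\cV=\int x\cdot J=0$. So the first claim follows from Theorem \ref{virial}.

Radial symmetry is due to \cite{CHVY}; it also follows quickly from Lemma \ref{seg}. Make all segments rigid and take $\gamma=\arctan$. Then $\cT_e=P_e=0$, so $\cA_e=0$ and $\xi$ is a.e. constant. Thus, for each $e$, $\rho$ is symmetric and decreasing about a hyperplane orthogonal to $e$. The hyperplanes of the coordinate directions meet at a center of symmetry of $\rho$. This point lies on all the other hyperplanes, since a probability density on $\R$ has at most one center of symmetry. Take it as the origin.

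Confinement gives a uniform $R_1\ge1$ with $\rho(B_{R_1})\ge3/4$. Monotonicity gives $\rho(r)\le Cr^{-d}$. So there is a uniform $R_2\ge R_1$ such that $(\rho-\rho(R_2))_+$, which is supported in $\overline B_{R_2}$, has mass at least $1/2$. The remainder $\min\{\rho,\rho(R_2)\}$ is radially decreasing, so it exerts an inward force, by the sign property in Lemma \ref{seg}. Hence $\partial_r(W*\rho)\ge cr^{-\alpha}$ for $r\ge2R_2$.

If $r\ge2R_2$ and $\rho(2r)>0$, we integrate $\partial_rp(\rho)=-\partial_r(W*\rho)$ over $[r,2r]$ and obtain
\[
cr^{-k}\le p(\rho(r))\le Cr^{-d(m-1)}.
\]
Since $d(m-1)>k$, this bounds $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trap}]
Fix $R\ge\max\{1,R_0\}$. Call $X$ a \emph{center} at time $t$ if \eqref{center} holds.

{\bf STEP 1}: motion of a center. At a center, the $X$-derivative of $\int\nabla\psi(x-X)\rho$ is $-I+O(\varepsilon)$. The time derivative of its $i$-th component is $\int\rho v\cdot\nabla\partial_i\psi$. This is $O(\varepsilon)$ by \eqref{weak} and \eqref{conv}, because $\nabla\partial_i\psi$ is constant on $B_{4R}$. By the implicit function theorem, a center continues as a $C^1$ curve with $|X'|\le C\varepsilon$, until the mass of $\{r\ge2R\}$ reaches $\varepsilon$.

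For $3R\le r\le15R$, the mass in $\{r<2R\}$ produces an inward velocity bounded below independently of $\varepsilon$. The remaining mass produces a velocity $O(\varepsilon^{1/d})$. This proves \eqref{inward}.

{\bf STEP 2}: the shell estimate at a center, for $t\ge1$. The argument is related to the local clustering lemma of \cite{S1D}. By \eqref{inward}, in the shell $3R\le r\le15R$,
\[
|v|^2\ge(c_0+\partial_rp(\rho))_+^2\ge c_0^2+2c_0\partial_rp(\rho).
\]
On a ray from $X$, put $y(r)=\int_r^{15R}\rho\,ds$ and $D_*=\int_{3R}^{15R}\rho|v|^2ds$. For a.e. ray,
\[
c_0^2y(r)\le D_*+2c_0\rho(r)^m,\qquad 3R\le r\le4R.
\]
Suppose $y(4R)>2D_*/c_0^2$. Then $-y'\ge(c_0y/4)^{1/m}$ on $[3R,4R]$, which forces $y(3R)\ge c$. This is impossible for small $\varepsilon$: by H\"older continuity, $\sup_{r\ge3R}\rho\to0$ as $\varepsilon\to0$. So $y(4R)\le2D_*/c_0^2$, and integration over the rays gives \eqref{shell}.

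{\bf STEP 3}: a center persists. By Lemmas \ref{times}, \ref{compact} and \ref{steady}, we may assume that $\rho(t_n,\cdot+x_n)$ converges to a radial steady state supported in $\overline B_R$. By the inverse function theorem, for large $n$ there is a center $x_n+o(1)$ at time $t_n$. Continue it to a maximal interval $[t_n,t_n^*)$.

Let $\zeta$ be a smooth cutoff equal to $0$ on $B_{4R}$ and to $1$ outside $B_{5R}$. On $[t_n,t_n^*)$,
\[
\Big|\frac d{dt}\int\zeta(x-X)\rho\Big|\le C\sqrt{\nu_0D}+C\nu_0\le CD.
\]
Suppose that $t_n^*<\infty$ for infinitely many $n$. At time $t_n^*$ the mass of $\{r\ge5R\}$ is at most $o(1)+C\int_{t_n}^\infty D\to0$. So a subsequence of $\rho(t_n^*,\cdot+X(t_n^*))$ converges to a compactly supported steady state, which has mass exactly $\varepsilon$ outside $B_{2R}$.

By Lemma \ref{steady}, this limit is radial about some $x_\infty$ and is supported in $\overline B_R(x_\infty)$. That ball meets $B_{2R}$, so it lies in $B_{4R}$, where $\nabla\psi(y)=y$. The first condition in \eqref{center} now gives $x_\infty=0$. Thus the limit has no mass outside $B_{2R}$, a contradiction. Hence $t_n^*=\infty$ for some $n$ with $t_n\ge1$, and we take $T=t_n$.
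\end{proof}

\section{Proof of Theorem \ref{tail}: the tail}

Apply Theorem \ref{trap} with $R\ge L_0$ so large that
\begin{equation}\label{Rlarge}
\sum_{j\ge0}(2^j\cdot6R)^{-\kappa}\le\frac12,
\end{equation}
and with $\varepsilon$ small. Constants may now depend on $R$, but not on $\varepsilon$. We work at a.e. $t\ge T$ and write $r=|x-X(t)|$.

Choose smooth radial cutoffs $\omega_1,\omega$, centered at $X$, with values in $[0,1]$. The function $\omega_1$ vanishes for $r\le6R$, equals $1$ for $r\ge7R$, and satisfies $|\nabla\omega_1|\le C\sqrt{\omega_1}$. The function $\omega$ vanishes for $r\le8R$ and equals $1$ for $r\ge9R$. The pair $\tau=\omega\rho$, $\sigma=(1-\omega)\rho$ is admissible and satisfies \eqref{mom}. For a large exponent $q$, put
\begin{gather*}
\chi=\min\Big\{1,\frac{(r-5R)_+}{10R}\Big\}^q,\qquad \mu=\int\chi\rho,\qquad \nu=\rho(\{6R\le r\le15R\}),\\
G=\nu+\int\omega_1\rho|v|^2,\qquad F=\int\tau\,W'(r).
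\end{gather*}
With $\delta=\int\tau\le\varepsilon$, we have
\begin{equation}\label{rel}
\delta+\nu\le C\mu,\qquad \mu\le\delta+\nu_0,\qquad G\le CD.
\end{equation}
By {\bf (A1)}, $W'$ takes comparable values at comparable arguments in $[1,\infty)$. Hence
\begin{equation}\label{force}
|u[\tau]|\le CF\qquad\text{for }r\le7R.
\end{equation}

\subsection{The mass of the tail}

\begin{lemma}\label{mass}
If $q$ is large enough, then $\mu'\le-c\nu+C\mu^{1-\eta}D$.
\end{lemma}

\begin{proof}
Put $s=r-5R$. We have $\Delta\chi\le C|\nabla\chi|/s$ as measures, since the corner at $r=15R$ is concave. By \eqref{inward},
\[
\mu'=\int\rho^m\Delta\chi+\int\rho\,(u-X')\cdot\nabla\chi\le\int\rho|\nabla\chi|\Big(\frac{C\rho^{m-1}}s-\frac{c_0}2\Big).
\]
Call a point with $0<s<10R$ \emph{bad} if $C\rho^{m-1}/s>c_0/4$. Then
\[
\mu'\le-c\nu+C\nu_0\sup_{\rm bad}s^{q-2}.
\]
By H\"older continuity, around a bad point there is a ball of radius $cs^{\max\{1,1/(\beta(m-1))\}}$ on which $\rho\ge cs^{1/(m-1)}$ and $\chi\ge cs^q$. So $\mu\ge cs^{q+q_0}$, with $q_0$ independent of $q$. Choose $q$ with $(q-2)/(q+q_0)\ge1-\eta$, and use \eqref{shell}.
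\end{proof}

\subsection{The force exerted by the tail}

\begin{lemma}\label{pull}
We have $\|J\|_{L^1}+F\le C\sqrt{\mu G}$.
\end{lemma}

\begin{proof}
Since $J=\omega^m\rho v+(\omega-\omega^m)\rho u-\rho^m\nabla\omega^m$, \eqref{rel} gives
\[
\|J\|_{L^1}+\nu\le\sqrt{\delta G}+C\nu\le C\sqrt{\mu G}.
\]
To bound $F$, assume $\delta>0$ and move the origin to $X$. We apply Lemma \ref{seg} with an odd $\gamma$ that equals $0$ on $[0,2R]$ and $1$ on $[3R,\infty)$. A segment at height $h$ is declared rigid if it contains a point $x'$ with $h>\sqrt\delta\,|x'|^{-d}$.

{\bf STEP 1}: the term $\cT_e$. The function $\gamma(x_e)\sigma$ is supported in $\{2R\le r\le9R\}$. We use \eqref{force} and \eqref{center} for $r\le7R$, and \eqref{conv} for $r\ge7R$. This gives
\[
|\cT_e|\le\|J\|_{L^1}+C\varepsilon F+C\nu.
\]

{\bf STEP 2}: the pressure. Loose points of $\Omega_\tau$ satisfy $h\le\sqrt\delta\,r^{-d}$, and $\langle\gamma'(x_e)\rangle\le C/r$. Put $b=\min\{m-1,1\}$, so that $db>k$. Then
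\[
\langle P_e\rangle\le C\int\frac{\tau^{m-1}}r\min\{\tau,\sqrt\delta\,r^{-d}\}\le C\delta^{b/2}\int\tau\,r^{-1-db}\le C\varepsilon^{b/2}F.
\]

{\bf STEP 3}: the attraction. Keep only the pairs $(a,a')$ such that $|y|\le2R$ and the piece of $a\in\Omega_\tau$ lies in $\{x_e\ge4R\}$ or in $\{x_e\le-4R\}$. On these pairs the integrand of $\cA_e$ is $|\partial_eW(x-y)|$.

Fix $a=(x,h)\in\Omega_\tau$, so that $r\ge8R$. A fixed proportion of directions satisfy $|x_e|\ge3r/4$, and for these $|\partial_eW(x-y)|\ge cW'(r)$. In such a direction $a$ is kept, unless it lies on a rigid segment of length $\Lambda>r/4$. In that case the point $x'$ satisfies $|x'|\le5\Lambda$, so
\[
\Lambda>\tfrac15(\sqrt\delta/h)^{1/d}.
\]
By \eqref{few} and $|\{\tau>h\}|\le\delta/h$, this happens for a proportion of directions at most $C\sqrt\delta$. For small $\varepsilon$ we conclude that $\langle\cA_e\rangle\ge cF$.

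Lemma \ref{seg} now gives $cF\le\|J\|_{L^1}+C\nu+C\varepsilon^{b/2}F$. The last term is absorbed for small $\varepsilon$.
\end{proof}

\subsection{The energy and second moment of the tail}

\begin{proof}[Proof of Theorem \ref{tail}]
With a large constant $K$, define
\begin{align*}
\cM&=\frac12M_2-\int\psi(x-X)\rho+1+\sup\psi,\\
\cE&=\tilde E+K\mu,\qquad \tilde E=\frac1{m-1}\int\omega_1\rho^m+\frac12\int\big(\rho\,W*\rho-\sigma\,W*\sigma\big).
\end{align*}

{\bf STEP 1}: the size of $\cE$. The interaction part of $\tilde E$ equals $\frac12\int\tau\,W*(\tau+2\sigma)$, which is at least $-C\delta$. By {\bf (A2)}, $W(s)\le C(1+s^{2\eta})$. By H\"older's inequality,
\[
\iint|x-y|^{2\eta}\tau(x)\rho(y)\le\delta^{1-\eta}(2M_2)^\eta.
\]
So for large $K$,
\begin{equation}\label{size}
\mu\le\cE\le C\mu^{1-\eta}\cM^\eta.
\end{equation}

{\bf STEP 2}: the derivative of $\cE$. The motion of the cutoffs contributes $O(\nu)$ to $\tilde E'$, because $X'$ is bounded and $W*\sigma$ is bounded on $\{r\le9R\}$. By \eqref{chain},
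\[
\tilde E'\le\int\rho v\cdot Z+C\nu,\qquad Z=\nabla\big(\omega_1p(\rho)+W*\rho-(1-\omega)W*\sigma\big).
\]
Expanding,
\[
Z+\omega_1v=\omega_1u+p(\rho)\nabla\omega_1-u[\tau]-\omega u[\sigma]+(W*\sigma)\nabla\omega.
\]
This vanishes for $r\ge9R$. For $r\le9R$ it is bounded by $C\sqrt{\omega_1}+CF$, by \eqref{force} and because $\omega_1=1$ for $r\ge7R$. Using Lemma \ref{pull} and Young's inequality,
\[
\tilde E'\le-(G-\nu)+C\sqrt{\nu G}+C\nu+CF\sqrt D\le-\tfrac12G+C\nu+C\mu D.
\]
Add $K$ times the inequality of Lemma \ref{mass}. For large $K$ the term $C\nu$ is absorbed. With \eqref{size}, this gives the first inequality in \eqref{odes}.

{\bf STEP 3}: the derivative of $\cM$. By \eqref{center} and $\int\rho v=0$,
\[
\cM'=\int\rho v\cdot Y,\qquad Y=(x-X)-\nabla\psi(x-X).
\]
The field $Y$ is Lipschitz, vanishes for $r\le4R$, and equals $x-X$ for $r\ge5R$. Insert it into \eqref{weak}, write $\rho=\tau+\sigma$, and compare with $\cV[\tau,\sigma]$.
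\begin{itemize}
\item The pressure terms differ by $O(\nu_0)$.
\item The $\sigma$--$\sigma$ interaction is $O(\nu_0)$, by \eqref{conv}.
\item The $\tau$--$\tau$ interactions agree.
\item The $\tau$--$\sigma$ interactions differ by $O(F)$, by \eqref{force}.
\end{itemize}
By \eqref{shell} and Lemma \ref{pull},
\begin{equation}\label{Mprime}
\cM'\le\cV[\tau,\sigma]+C\sqrt{\mu G}+CD.
\end{equation}

Suppose first that $\mu\ge2\delta$. Then \eqref{rel} gives $\mu\le2\nu_0\le CD$. Since $\cV\le C\delta$ and $G\le CD$, we get $\cM'\le CD$.

Suppose now that $\mu<2\delta$, so that $\mu>0$. We have $\iint_{|x-y|\ge6R}\tau(x)\rho(y)>\delta/2$. By \eqref{Rlarge}, there is $L\ge6R$ with $\Pi(L)\ge\delta L^{-\kappa}$. Then
\[
L^{2-\kappa}\le2M_2/\delta\le C\cM/\mu.
\]
Theorem \ref{virial}, Lemma \ref{pull} and \eqref{Mprime} give
\[
\cM'\le-c\mu L^{-k-\kappa}+CL^\theta\sqrt{\mu G}+CD\le CL^{2\theta+k+\kappa}G+CD.
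\]
By \eqref{exps} and $\eta=\kappa/4$,
\[
2\theta+k+\kappa\le2-2\kappa\le(2-\kappa)(1-2\eta)\le(2-\kappa)(1-\eta)^2.
\]
Together with \eqref{size}, this yields
\[
L^{2\theta+k+\kappa}\le C(\cM/\mu)^{(1-\eta)^2}\le C(\cM/\cE)^{1-\eta},
\]
which is the second inequality in \eqref{odes}.
\end{proof}

\section{Proofs of Theorem \ref{radial} and Proposition \ref{sharp}}

We use the logarithmic test functions of \cite{S2D}, together with a touching argument in the spirit of the mass comparison in \cite{KY}. The identity \eqref{erc} extends to general $W$ a computation made in \cite{S2D} for power laws.

\begin{proof}[Proof of Theorem \ref{radial}]
{\bf STEP 1}: the interaction of two circles. Let $|x|=r\ne r'=|y|$, let $\varphi$ be the angle between $x$ and $y$, and put $\ell=|x-y|$ and $w=W'(\ell)/\ell$. Then
\[
\Big(\frac x{r^2}-\frac y{r'^2}\Big)\cdot\nabla W(x-y)=2w\sin^2\varphi-\frac{\ell W'(\ell)}{rr'}\cos\varphi.
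\]
Integrate the last term by parts, using $\partial_\varphi\ell=rr'\sin\varphi/\ell$. This gives
\begin{equation}\label{erc}
\begin{split}
\int_{-\pi}^\pi\Big(\frac x{r^2}-\frac y{r'^2}\Big)\cdot\nabla W(x-y)\,d\varphi
&=\int_{-\pi}^\pi\big(3w+W''(\ell)\big)\sin^2\varphi\,d\varphi\\
&\ge(3-\alpha)\int_{-\pi}^\pi w\sin^2\varphi\,d\varphi.
\end{split}
\end{equation}
For $r'<r$ we also have
\[
\frac x{r^2}\cdot\nabla W(x-y)=w\Big(1-\frac{r'}r\cos\varphi\Big)\ge\frac12w\sin^2\varphi.
\]
Since $\ell^\alpha W'(\ell)$ is nondecreasing, $\int w\sin^2\varphi\,d\varphi\ge cL^{-\alpha-1}$ whenever $2\le r\le3L$ and $r'\le3L$.

{\bf STEP 2}: the logarithmic moments. Take $L\ge6$ large, with $\rho_\ini$ supported in $B_{L/3}$. For $z\in\R$ put $s=L\exp(-z)$ and
\[
U(t,z)=\int\Big(\ln\frac{|x|}s\Big)_+\rho\,dx,\qquad Q(s)=\rho(\{|x|>s\}).
\]
For $t>0$ the solution is continuous, $\partial_zU=Q(s)$ and $\partial_z^2U=2\pi s^2\rho(s)$. Moreover,
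\[
\partial_tU=2\pi\rho(s)^m+\int_{|x|>s}\frac{x\cdot u}{|x|^2}\rho.
\]
In the last integral, symmetrize the pairs with both points outside $B_s$. By STEP 1, every pair of circles contributes a nonpositive amount. For $0\le z\le1$ we obtain
\begin{equation}\label{Ut}
\partial_tU\le2\pi\rho(s)^m-cL^{-\alpha-1}\big(Q(s)-Q(3L)\big)\big(1-Q(3L)\big).
\end{equation}

{\bf STEP 3}: the barrier. Put $q=m/(m-1)$ and
\[
\bar U(z)=\int_0^z\min\{1,\zeta_+^q\}\,d\zeta,\qquad H(t)=\max_z\big(U(t,z)-\bar U(z)\big).
\]
The function $U-\bar U$ is nondecreasing for $z\le0$ and nonincreasing for $z\ge1$. So the maximum is attained in $[0,1]$. Also $H(t)\ge U(t,0)\ge Q(3L)$ and $H(0)=0$.

At a maximum point $z\in[0,1]$ we have $Q(s)=z^q$ and $2\pi s^2\rho(s)\le qz^{q-1}$; if $z=1$, we differentiate from the left. Since $(q-1)m=q$, it follows that $\rho(s)^m\le CL^{-2m}z^q$. As long as $H\le1/2$, \eqref{Ut} gives, at the maximum point,
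\[
\partial_tU\le CL^{-2m}z^q-cL^{-\alpha-1}(z^q-H)\le CH.
\]
The last step holds for large $L$, because $2m>\alpha+1$. The function $H$ is continuous, and locally Lipschitz for $t>0$. Hence $H'\le CH$ a.e. while $H\le1/2$, and so $H\equiv0$. Therefore $U(t,0)=0$, which means that $\rho(t)$ is supported in $\overline B_L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
We use the Hardy--Littlewood--Sobolev inequality as in \cite{BCL}. Since $2(m-1)\le\alpha-1$, we have $rW'(r)\le\lambda r^{-2(m-1)}$. So
\[
\iint|x-y|W'(|x-y|)\rho(x)\rho(y)\le C\lambda\|\rho\|_{L^{2/(3-m)}}^2\le C\lambda\int\rho^m.
\]
For small $\lambda$, \eqref{weak} gives $M_2'\ge\int\rho^m$. Tightness up to translations would bound $\int\rho^m$ from below, and then $M_2(t)\ge ct$. On the other hand, $|M_2'|\le2\sqrt{M_2D}$ and $D$ is integrable, so
\[
\sqrt{M_2(t)}\le\sqrt{M_2(0)}+\int_0^t\sqrt D=o(\sqrt t).
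\]
This is a contradiction.
\end{proof}

\end{document}
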